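\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\rr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb H}

\title{Power-Law Decay of Correlations at the Critical Point\\ of the Supersymmetric Hyperbolic $\sigma$-model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\HH^{2|2}$ nonlinear $\sigma$-model on $\Z^d$, $d\ge3$, has a transition between a localized and a delocalized phase. We prove that the critical point is governed by power laws: in a box of radius $n$, the expectation of $e^{t_0/2}$ at the centre lies between $cn^{1-d}$ and $Cn^{-\alpha}$, with $\alpha=\alpha(d)>0$. The upper bound holds uniformly on the recurrent side of the transition. It gives polynomial decay of two-point functions and a power-law bound on the order parameter. The results also hold for the mixing field of the edge reinforced random walk. In particular, the escape probability of the critical edge reinforced random walk, and that of the critical vertex reinforced jump process, decay polynomially.
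\end{abstract}

\section{Introduction}
We first define the model. Let $(V,E)$ be a finite connected graph, with parallel edges allowed, weights $W_e>0$ and a root $o$. On configurations $t\in\R^V$ with $t_o=0$ consider
\begin{equation}\label{E:meas}
d\P_o(t)=e^{-\sum_{ij\in E}W_{ij}(\cosh(t_i-t_j)-1)}
\Big[\sum_{\mathcal T}\prod_{ij\in\mathcal T}W_{ij}e^{t_i+t_j}\Big]^{1/2}
\prod_{i\ne o}\frac{e^{-t_i}dt_i}{\sqrt{2\pi}},
\end{equation}
where $\mathcal T$ runs over spanning trees. This is the $t$-marginal of Zirnbauer's $\HH^{2|2}$ model \cite{Z}, and it is the case $a=1/2$ of the measures studied in \cite{C}. It has total mass one for all $W$ \cite{DSZ}. We write $\psi=e^t$.

On $\Z^d$ we consider two families of weights, each indexed by $w>0$:
\begin{itemize}
\item[(C)] $W_e=w$ for all $e$;
\item[(G)] the $W_e$ are independent Gamma variables of shape $w$ and scale $1$.
\end{itemize}
In case (G), probabilities and expectations include the average over $W$.

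To \emph{wire} a set means to identify its vertices and discard the resulting loops. Let $B_n(x)=x+[-n,n]^d$ and $B_n=B_n(0)$. Wire the complement of $B_n$ and take it as the root $\partial$. The quantity we study is
\[
\theta_n=\theta_n(w)=\E_\partial\big[e^{t_0/2}\big],\qquad \theta_{-1}:=1 .
\]
It decreases in $n$, and its limit $\theta_\infty(w)$ is an order parameter for the model.

\subsection{Overview and Motivation}
Sabot and Tarr\`es \cite{ST} identified \eqref{E:meas} as the mixing measure of the vertex reinforced jump process (VRJP). Under (G), the jump chain of the VRJP is the edge reinforced random walk (ERRW) with initial weights $w$. For small $w$, correlations decay exponentially and the walks are recurrent \cite{DS,ST,ACK,CZ}. For $d\ge3$ and large $w$, the $t$-field is tight and the walks are transient \cite{DSZ,ST,DST}. Poudevigne \cite{P} proved that for each family there is a single threshold $w_c\in(0,\infty)$ between recurrence and transience. By the work of Sabot and Zeng \cite{SZ},
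\begin{equation}\label{E:phases}
\theta_\infty(w)=0\ \text{ for } w<w_c,\qquad \theta_\infty(w)>0\ \text{ for } w>w_c .
\end{equation}
Integrability of $\psi$ in the transient phase is studied in \cite{R,BLPS}.

The model was introduced to describe the Anderson transition, so its critical behaviour is a central question; see the open problems in \cite{BH}. Physicists predict power laws at $w_c$. The rigorous results that we know concern trees, where the answer is different. There the critical field decays like $e^{-cn^{1/3}}$ \cite{R} and the transition has infinite order \cite{PW}.

In two dimensions, polynomial decay of $e^{p(t_v-t_0)}$ was proved in \cite{S,KP} and extended to the $\HH^{2|2N}$ models in \cite{C}. Those proofs use harmonic deformations, and hence the recurrence of $\Z^2$. For $d\ge3$ they give nothing, and any proof of decay must use that $w\le w_c$.

\subsection{Summary of Results and Discussion}
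Throughout, $d\ge3$ and the weights are given by (C) or (G). Constants $C,c_1,c_2,\dots$ depend only on $d$.

\begin{theorem}[Power Laws at the Critical Point]\label{T:main}
There is $\alpha=\alpha(d)>0$ such that for all $w\le w_c$ and $n\ge1$,
\[
\theta_n(w)\le Cn^{-\alpha}.
\]
At the critical point,
\[
\frac1{2d(2n+1)^{d-1}}\le\theta_n(w_c)\le Cn^{-\alpha}.
\]
\end{theorem}

The next result is the counterpart, for $d\geq3$ and up to the critical point, of the two-dimensional bounds above.

\begin{theorem}[Decay of Two-Point Functions]\label{T:two}
Let $w\le w_c$ and $0<p<1$. On any finite connected $\Lambda\subset\Z^d$ containing $0$ and $v\neq0$, with free boundary and root $0$,
\[
\E_0\big[e^{p(t_v-t_0)}\big]\le C|v|^{-4\alpha\min(p,1-p)} .
\]
\end{theorem}

\begin{theorem}[Order Parameter and Escape Probability]\label{T:cons}
For $w_c\le w\le w_c+1$,
\[
\theta_\infty(w)\le C(w-w_c)^{2\alpha/(d+2\alpha)}.
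\]
Moreover, there is $\alpha'=\alpha'(d)>0$ such that, at their critical points, the VRJP and the ERRW started at $0$ leave $B_n$ before returning to $0$ with probability at most $Cn^{-\alpha'}$.
\end{theorem}

The exponent $\alpha$ that we obtain is very small. We do not prove exponential decay throughout $w<w_c$. The lower bound in Theorem \ref{T:main} is a finite-size argument of Simon--Lieb type. The substance of the paper is the upper bound, whose proof has three steps.

First, we use the VRJP to define a deterministic resistance $\rr(A,T)$ between sets. It obeys Rayleigh monotonicity and a parallel law. It also obeys a gluing inequality, which allows us to replace the source by the wired trace of the walk (Section \ref{S:res}). Second, suppose that at one scale every path has small resistance in every direction. We show that the same then holds at all larger scales, and that $\theta_\infty>0$ (Section \ref{S:crit}). Third, we show that if $\theta_n$ decays more slowly than a small power, then this hypothesis holds at some scale (Section \ref{S:slow}). Section \ref{S:rep} recalls the facts that we need, and Section \ref{S:proofs} completes the proofs.

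Poudevigne's convex monotonicity \cite{P} underlies the first step. The use of a gluing inequality in a renormalization without sprinkling is inspired by Kozma and Nitzan \cite{KN}. Their conjectured inequality was recently proved, giving $\theta(p_c)=0$ for percolation; see \cite{BR}. Steering by lattice symmetries goes back to Grimmett and Marstrand \cite{GM}. We use no result from percolation theory.

\section{The Two Dual Representations}\label{S:rep}
\subsection{The Schr\"odinger operator}
Changing the root multiplies the law of the gradients of $t$ by a simple factor: $d\P_a=(\psi_a/\psi_o)\,d\P_o$. In particular $\E_o\psi_a=1$.

Put $2\beta_i=\sum_jW_{ij}\psi_j/\psi_i$ and $H=2\beta-W$, so that $H\psi=0$. For $U\not\ni o$, the restriction $H_U$ is positive definite. Its inverse $G_U$ is a sum of positive weights over paths in $U$, and so increases with $U$. We use the following facts from \cite{STZ,LW} and \cite[Lemmas 4 and 5]{SZ}.
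\begin{itemize}
\item For every $h\in[0,\infty)^U$,
\[
\nu_U^h(d\beta)=(2/\pi)^{|U|/2}\,\mathbf 1_{H_U>0}\,e^{-\frac12\langle1,H_U1\rangle-\frac12\langle h,G_Uh\rangle+\langle h,1\rangle}(\det H_U)^{-1/2}d\beta
\]
is a probability measure. Its marginal on $U'\subset U$ is $\nu_{U'}^{h'}$, with $h'_i=h_i+\sum_{j\in U\setminus U'}W_{ij}$.
\item Under $\P_o$, the law of $\beta_U$ is $\nu_U^{h^U}$, where $h^U_i=\sum_{j\notin U}W_{ij}$. In particular, it depends only on the weights of the edges meeting $U$, and the restrictions of $\beta$ to disjoint non-adjacent sets are independent.
\item Given $\beta_U$, the field $\psi$ on $V\setminus U$ has the law $\P_o$ for the weights $W+WG_UW$, with loops discarded.
\end{itemize}

For $x\in U$ it follows that $\psi_U(x):=(G_Uh^U)(x)=\E_o[\psi_x\mid\beta_U]$. We set $\psi_\emptyset=1$ and $G_\emptyset=0$. Then $\theta_n=\E\sqrt{\psi_{B_n}(0)}$, and $\E\sqrt{\psi_U(x)}$ decreases in $U$ by Jensen's inequality.

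Comparing $\nu^{h}$ with $\nu^{h+\lambda\delta_x}$ gives the exponential martingale of \cite{SZ}. For $\lambda\geq0$, $x\in U'$, and $U\subset U'$ which is empty or contains $x$,
\begin{equation}\label{E:expm}
\E_o\big[e^{-\lambda\psi_{U'}(x)-\frac12\lambda^2G_{U'}(x,x)}\,\big|\,\beta_U\big]=e^{-\lambda\psi_U(x)-\frac12\lambda^2G_U(x,x)}.
\end{equation}

Suppose that the graph contains the cubes $B_s(x)$ and $B_s(y)$ with all their incident edges, that the root lies outside them, and that $|x-y|_\infty\ge2s+2$. Condition on $\beta$ in the two cubes. Concavity and independence give
\begin{equation}\label{E:pair}
\E_o\sqrt{\psi_x\psi_y}\le\theta_s^2 .
\end{equation}

Now take $U=V\setminus\{a,b\}$. The \emph{effective weight} $\eta=W_{ab}+(WG_UW)(a,b)$ has the same law under $\P_a$ and $\P_b$. Given $\eta$, the ratio $\xi=\psi_b/\psi_a$ has under $\P_a$ the inverse Gaussian density
\[
p_\eta(x)=\sqrt{\eta/(2\pi x^3)}\;e^{-\eta(x-1)^2/(2x)} .
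\]
For the conductances $c_{ij}=W_{ij}\psi_i\psi_j$, the effective conductance between $a$ and $b$ is $\eta\psi_a\psi_b$. The substitution $N=\sqrt\eta(\sqrt\xi-1/\sqrt\xi)$ gives
\begin{equation}\label{E:g}
\E_a[\sqrt\xi\mid\eta]=\E_N\sqrt{\frac{\eta}{\eta+N^2/4}}=\int(1-e^{-c\eta})\,m(dc).
\end{equation}
Here $N$ is a standard Gaussian, and $m$ is a fixed positive measure, which exists because the middle expression is a bounded Bernstein function of $\eta$ vanishing at $0$.

Finally we recall Poudevigne's theorem \cite[Theorems 5 and 6]{P}. For convex $f$ and deterministic $\mu\in[0,\infty)^V$, the expectation $\E_of(\langle\mu,\psi\rangle)$ does not increase when weights are increased, nor when vertices are wired and their $\mu$-masses added.

\subsection{The reinforced walk}
The VRJP jumps from $i$ to $j$ at rate $W_{ij}L_j$, where $L_j$ is one plus the time spent at $j$ so far. Start it at $a$, and change time so that the time spent at $i$ becomes $L_i^2-1$. By \cite{ST}, it is then a mixture, over $\psi\sim\P_a$, of Markov processes with rates $c_{ij}/(2\psi_i^2)$. For such a Markov process started at $x$, the time spent at $x$ before hitting a set $B$ is exponential with rate $\mathcal C(x,B)/(2\psi_x^2)$, where $\mathcal C$ is the effective conductance.

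Let $\sigma_c$ be the time at which $L_a$ reaches $1+c$, and let $\tau_b$ be the hitting time of $b$. Put $\lambda=\eta\xi(2c+c^2)/2$. Integrating against $p_\eta$ gives
\begin{equation}\label{E:IG}
\E_a[e^{-\lambda}\mid\eta]=e^{-c\eta},\qquad \E_a[e^{-\lambda}\eta/\xi\mid\eta]=e^{-c\eta}\big((1+c)\eta+1\big).
\end{equation}
Therefore
\begin{equation}\label{E:Y}
Y(a,b;c):=\P_a(\sigma_c<\tau_b)=\E e^{-c\eta}=Y(b,a;c).
\end{equation}
For $c\ge1$ we have $1-e^{-c\eta}\le\sqrt c\,\min(1,\sqrt\eta)$. So \eqref{E:g} gives
\begin{equation}\label{E:Ytheta}
1-Y(0,B_n^c;c)\le C\sqrt c\;\theta_n\qquad(c\geq1).
\end{equation}

We will also use the \emph{restart property}. After a stopping time, divide each $L_i$ by its current value and change time accordingly. The future is then a VRJP with weights $W_{ij}L_iL_j$. In case (C), these are at least the original weights. In case (G), the likelihood of the trajectory is proportional to $\prod W_{ij}^{N_{ij}}e^{-W_{ij}(L_iL_j-1)}$, where $N_{ij}$ counts crossings. So, given the trajectory, the new weights are independent Gamma variables of shapes $w+N_{ij}$. In both cases the new weights stochastically dominate the original ones.

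\section{A Resistance for the Reinforced Walk}\label{S:res}
\subsection{Monotonicity and the parallel law}
\begin{lemma}\label{L:mono}
$Y(a,b;c)$ is non-increasing in every weight.
\end{lemma}
\begin{proof}
Choose $k>1$ with $(k-1)^2/(2k)=c$, and let $f(x)=(x-k)_+$. Add $\omega\geq1$ to $W_{ab}$. This replaces $\eta$ by $\eta+\omega$. Let $\mu_\omega$ be the probability measure proportional to $f(x)p_\omega(x)dx$. Then
\[
\frac{\int fp_{\eta+\omega}}{\int fp_\omega}=\sqrt{1+\eta/\omega}\int e^{-\eta(x-1)^2/(2x)}\mu_\omega(dx).
\]
By Poudevigne's theorem, the expectation of the left side is non-increasing in the weights. The measure $\mu_\omega$ lives on $[k,\infty)$ and tends to $\delta_k$ as $\omega\to\infty$. So the right side is at most $\sqrt{1+\eta}\,e^{-c\eta}$, and it tends to $e^{-c\eta}$. Dominated convergence finishes the proof.
\end{proof}

Letting weights tend to zero in the walk description of $Y$ shows that deleting edges increases $Y$. Restarting at $\sigma_c$ gives
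\begin{equation}\label{E:sub}
Y\big(a,b;(1+c)(1+c')-1\big)\le Y(a,b;c)\,Y(a,b;c').
\end{equation}
Define
\[
\rr(a,b)=\inf\{c>0:\ Y(a,b;c)\le e^{-1}\}.
\]
For $A,T,D\subset\Z^d$ with $D$ finite, let $\rr(A,T;D)$ be this quantity on the graph induced by $D$, with $A\cap D$ and $T\cap D$ each wired. It is $0$ if these two sets meet.

\begin{lemma}\label{L:rules}
\begin{itemize}
\item[(i)] $\rr(A,T;D)$ is non-increasing in each of $A$, $T$ and $D$.
\item[(ii)] If $D_1,\dots,D_m\subset D$ are disjoint, then $\rr(A,T;D)^{-1}\ge\sum_i\rr(A,T;D_i)^{-1}$.
\item[(iii)] $Y(a,b;c)\le e^{1-c/(2\rr(a,b))}$ for $c\le1$.
\end{itemize}
\end{lemma}
\begin{proof}
A larger target is hit sooner. The same then holds for the source, by the symmetry in \eqref{E:Y}. Monotonicity in $D$ follows by deleting edges. This proves (i).

For (ii), delete all edges that do not lie inside some $D_i$. Then $\eta$ is a sum of independent terms $\eta_i$. Write $\rr_i=\rr(A,T;D_i)$. For $c\le\rr_i$, Jensen's inequality gives $\E e^{-c\eta_i}\le e^{-c/\rr_i}$. Take $c=(\sum_i\rr_i^{-1})^{-1}$.

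For (iii), iterate \eqref{E:sub} and use $\log(1+c)\ge c/2$.
\end{proof}

\subsection{Gluing}
For the VRJP started at $a$, let $\Gamma_c$ be its trace, that is, the set of vertices visited up to time $\sigma_c$.

\begin{lemma}[Gluing Inequality]\label{L:glue}
Let $\mathcal A$ be a family of vertex sets containing $a$. Suppose that $\rr(\Gamma,b)\le\eps$ for every $\Gamma\in\mathcal A$, where $\Gamma$ is wired. Then for $c\le1$,
\[
\P_a(\sigma_c<\tau_b,\ \Gamma_c\in\mathcal A)\le C(\eps/c)^{2/3},
\]
with a universal constant $C$.
\end{lemma}
\begin{proof}
We may assume that $\eps/c$ is small. Then $s:=2\eps(1+\log(c/\eps))\le c$. Continue the walk until $\tau_b$, and then until $L_b=1+s$. Let $F$ be the event that it visits $\Gamma_c$ during this last period. Restart at $\tau_b$. By Lemmas \ref{L:mono} and \ref{L:rules}(iii),
\[
\P_a(\sigma_c<\tau_b,\ \Gamma_c\in\mathcal A,\ F^c)\le e^{1-s/(2\eps)}=\eps/c .
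\]

It remains to bound $\P_a(\sigma_c<\tau_b,F)$. Condition on $(W,\psi)$, and write $\mathsf P$ for the law of the resulting Markov process. Let $\varphi$ be the voltage with $\varphi(a)=1$ and $\varphi(b)=0$, and let $\mathcal C=\eta\psi_a\psi_b$. Use $(\varphi-r)_+/(1-r)$ and $\min(\varphi/r,1)$ as test functions in Dirichlet's principle. This gives
\[
\mathcal C(a,\{\varphi<r\})\le\frac{\mathcal C}{1-r}\quad(0<r<1),\qquad \mathcal C(b,\{\varphi\ge r\})\le\frac{\mathcal C}{r}\quad(0<r\le1).
\]
Put
\[
\lambda=\frac{\mathcal C(2c+c^2)}{2\psi_a^2},\qquad \lambda'=\frac{\mathcal C(2s+s^2)}{2\psi_b^2},\qquad M=\min_{\Gamma_c}\frac{\varphi}{1-\varphi}\in[0,\infty].
\]
Then $\mathsf P(\sigma_c<\tau_b)=e^{-\lambda}$. The first conductance bound, with $u=r/(1-r)$, gives
\[
\mathsf P(\sigma_c<\tau_b,\ M<u)\le e^{-\lambda}-e^{-\lambda(1+u)}\le e^{-\lambda}(\lambda u)^{3/4}.
\]
On $F$, the walk from $b$ must reach $\{\varphi\ge\min_{\Gamma_c}\varphi\}$. By the second bound and the strong Markov property at $\tau_b$, this has conditional probability at most $\lambda'+\min(1,\lambda'/M)$. Hence
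\[
\mathsf P(\sigma_c<\tau_b,F)\le e^{-\lambda}\lambda'+\int_0^1\mathsf P(\sigma_c<\tau_b,\ M<\lambda'/u)\,du\le e^{-\lambda}\big(\lambda'+4(\lambda\lambda')^{3/4}\big).
\]
Now $\lambda\lambda'\le\frac94cs\eta^2$ and $\lambda'\le\frac32s\eta/\xi$. By \eqref{E:IG}, the expectation of the right side is at most
\[
C\,\E\big[e^{-c\eta}\big(s\eta+s+(cs\eta^2)^{3/4}\big)\big]\le C(s/c)^{3/4}\le C(\eps/c)^{2/3}.\qedhere
\]
\end{proof}

Below, $a$ and $b$ will be wired subsets of $\Z^d$, and $a$ will be connected. We regard the trace as a connected subset of $\Z^d$ containing the source. Wiring the target does not affect the walk before it hits the target.

\section{A Finite Size Criterion for Long Range Order}\label{S:crit}
An \emph{$\ell$-arm at $x$} is a nearest-neighbour path in $B_\ell(x)$ from $x$ to a point at $\ell^\infty$-distance $\ell$. A connected set of $\ell^\infty$-diameter at least $2\ell$ contains an $\ell$-arm at each of its points. Fix $K=10d$ and consider the following hypothesis.

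\medskip\noindent
$\mathbf H(\ell,\eps)$: for every $\ell$-arm $\Gamma$ at $0$ and every unit vector $v\in\R^d$,
\[
\rr\big(\Gamma,\{z:\langle z,v\rangle\ge\ell\};B_{K\ell}\big)\le\eps .
\]

\begin{proposition}\label{P:crit}
There is $\eps_0=\eps_0(d)>0$ such that, if $\mathbf H(\ell,\eps_0)$ holds for some $\ell\geq1$, then $\theta_\infty>0$.
\end{proposition}

\subsection{Following a curve}
Let $\rho=dK^2+1$. For $y\in\R^d$, let $U(y)$ and $U^+(y)$ be the sets of lattice points within Euclidean distance $\rho\ell$ and $2\rho\ell$ of $y$. If $x\in U(y)$, then $B_{K\ell}(x)\subset U^+(y)$.

\begin{lemma}\label{L:series}
Assume $\mathbf H(\ell,\eps)$. Let $y_0,\dots,y_n\in\R^d$ satisfy $|y_{i+1}-y_i|\le\ell/2$, and let $D$ contain every $U^+(y_i)$. Let $A\subset D$ be a connected set of diameter at least $2\ell$ which meets $U(y_0)$. Run the VRJP on $D$ from the wired set $A$. For $c\le1$, the trace $\Gamma_c$ meets every $U(y_i)$ with probability at least $1-Cn(\eps/c)^{2/3}$. Consequently
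\[
\rr(A,U(y_n);D)\le Cn^{3/2}\eps,
\]
provided that the right side is at most $1$.
\end{lemma}
\begin{proof}
Let $\Gamma\supset A$ be a connected set which contains a point $x\in U(y_i)$ and misses $U(y_{i+1})$. Put $p=|y_{i+1}-x|\in(\rho\ell,\rho\ell+\ell/2]$ and $v=(y_{i+1}-x)/p$. If $z\in B_{K\ell}(x)$ and $\langle z-x,v\rangle\ge\ell$, then
\[
|z-y_{i+1}|^2\le p^2-2p\ell+dK^2\ell^2\le(p-\ell/2)^2 ,
\]
so $z\in U(y_{i+1})$. Since $\Gamma$ contains an $\ell$-arm at $x$, we get $\rr(\Gamma,U(y_{i+1});D)\le\eps$. By Lemma \ref{L:glue}, the trace meets $U(y_i)$ and misses $U(y_{i+1})$ with probability at most $C(\eps/c)^{2/3}$. Sum over $i$. For the last claim, take $c$ to be a large multiple of $n^{3/2}\eps$.
\end{proof}

\subsection{Changing the scale}
The next lemma is the only place in the renormalization where we use $d\ge3$.

\begin{lemma}\label{L:RG}
There are an integer $R\geq2$ and $\eps_1>0$, depending only on $d$, such that $\mathbf H(\ell,\eps)$ implies $\mathbf H(R\ell,\eps/2)$ whenever $\eps\le\eps_1$.
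\end{lemma}
\begin{proof}
In this proof, $C$ does not depend on $R$. We take $R$ large, and then $\eps_1$ so small that all resistance bounds below are at most $1$.

Let $\Gamma$ be an $R\ell$-arm at $0$ with endpoint $z_*$. Let $v$ be a unit vector and $T=\{z:\langle z,v\rangle\ge R\ell\}$. Write $z_*=\gamma_1v+\gamma_2v^\perp$, where $v^\perp$ is a unit vector orthogonal to $v$ and $\gamma_2\ge0$. Let $\varsigma=\pm1$ be such that $\varsigma\gamma_1\ge0$. Set
\[
u_1=(\varsigma v+v^\perp)/\sqrt2,\qquad u_2=(v-\varsigma v^\perp)/\sqrt2 ,
\]
and let $u_3$ be a unit vector orthogonal to both. Then
\[
\langle z_*,u_1\rangle\ge R\ell/\sqrt2,\qquad\langle u_2,v\rangle=1/\sqrt2,\qquad\langle u_3,v\rangle=0 .
\]
We can therefore choose at least $R/(8\rho)$ points $x\in\Gamma$ for which the slabs
\[
D_x=\{z\in B_{KR\ell}:\ |\langle z-x,u_1\rangle|\le2\rho\ell\}
\]
are disjoint. Fix such a point, and let $A\subset\Gamma$ be a $2\ell$-arm at $x$. We claim that
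\begin{equation}\label{E:slab}
\rr(A,T;D_x)\le CR^{9/10}\eps .
\end{equation}
Given this, the parallel law yields $\rr(\Gamma,T;B_{KR\ell})\le CR^{-1/10}\eps\le\eps/2$, as required.

To prove \eqref{E:slab} we build a comb inside the slab. Let $J=\lceil R^{3/5}\rceil$. For $0\le k<J$ put
\[
p_k=x+5\rho\ell k\,u_3,\qquad q_k=p_k+2(\sqrt d+1)R\ell\,u_2 .
\]
For $R$ large, $U(q_k)\subset T$. The closed $2\rho\ell$-neighbourhoods of the segments $[p_k,q_k]$ are disjoint. Their lattice points lie in $D_x$, and the same is true for the segment $[p_0,p_{J-1}]$.

Let $\mathcal A$ be the family of connected subsets of $D_x$ which contain $A$ and meet every $U(p_k)$. A set $\Gamma'\in\mathcal A$ contains a $2\ell$-arm at a point of each $U(p_k)$. Apply Lemma \ref{L:series} along each segment $[p_k,q_k]$, which takes at most $CR$ steps. Then apply the parallel law to the $J$ tubes. We get
\[
\rr(\Gamma',T;D_x)\le CR^{3/2}\eps/J\le CR^{9/10}\eps .
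\]
Now run the VRJP on $D_x$ from $A$. Lemma \ref{L:series} along $[p_0,p_{J-1}]$ bounds the probability that $\Gamma_c\notin\mathcal A$, and Lemma \ref{L:glue} treats the remaining event. For $c\le1$,
\[
\P(\sigma_c<\tau_T)\le CJ(\eps/c)^{2/3}+C(R^{9/10}\eps/c)^{2/3}\le CR^{3/5}(\eps/c)^{2/3}.
\]
This is at most $e^{-1}$ when $c$ is a large multiple of $R^{9/10}\eps$, which proves \eqref{E:slab}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:crit}]
Take $\eps_0\le\eps_1$ and put $\ell_k=R^k\ell$. By Lemma \ref{L:RG}, $\mathbf H(\ell_k,2^{-k}\eps_0)$ holds for all $k$. Start the VRJP from the wired cube $A=B_{2\ell+1}$. Let $E_k$ be the event that its trace $\Gamma_1$ is not contained in $B_{2\ell_k}$. The event $E_0$ always holds.

Apply Lemma \ref{L:series} at scale $\ell_k$, in a large box. It shows that a connected set which contains $0$ and leaves $B_{2\ell_k}$ has resistance at most $C2^{-k}\eps_0$ to $B_{2\ell_{k+1}}^c$. By Lemma \ref{L:glue}, $\P(E_k\setminus E_{k+1})\le C(2^{-k}\eps_0)^{2/3}$. For small $\eps_0$ we conclude that $Y(A,B_N^c;1)\le1/2$ for all large $N$.

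By symmetry we may run the walk from $B_N^c$ instead. A union bound over the point at which it hits $A$, followed by \eqref{E:Ytheta}, gives
\[
\tfrac12\le\sum_{x\in A}\big(1-Y(x,B_N^c;1)\big)\le C|A|\,\theta_{N-2\ell-1}.
\]
Let $N\to\infty$.
\end{proof}

\section{Slow Decay Implies the Criterion}\label{S:slow}
\begin{proposition}\label{P:slow}
For every $\eps>0$ there are $\delta>0$ and $n_0$, depending only on $d$ and $\eps$, with the following property. If $n\ge n_0$ and
\begin{equation}\label{E:reg}
\theta_s\le\theta_n\Big(\frac{n+2}{s+2}\Big)^{\delta}\qquad\text{for all }-1\le s\le n,
\end{equation}
then $\mathbf H(\ell,\eps)$ holds with $\ell=\lfloor n/K\rfloor$.
\end{proposition}

The idea is to place a charge proportional to $\sqrt{\psi_x}$ at points $x$ of the arm. By \eqref{E:pair}, this charge is spread out at every scale. By \eqref{E:reg}, a typical charged point meets little resistance at the largest scales. The potential of the charge therefore has small energy.

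The proof occupies the rest of this section. It uses two auxiliary parameters, a large integer $j$ and a small $\gamma>0$. They are chosen before $\delta\le1/48$ and $n_0$, and the constants $C,c_i$ do not depend on them.

\subsection{The domain}
Fix an $\ell$-arm $\Gamma$ at $0$ and a unit vector $v$. By symmetry assume that $v_1\ge v_i\ge0$ for all $i$. Put $b=3d\ell$ and
\[
D=\{z\in B_{b+2\ell}:z_1\le b\},\qquad T=\{z\in\partial D:\ z_1=b+1,\ z_i\ge-\ell\text{ for }i\ge2\},
\]
where $\partial D$ is the outer vertex boundary. Then $D\cup\partial D\subset B_{K\ell}$, and $\langle z,v\rangle\ge\ell$ on $T$. For $x\in\Gamma$ we have $B_\ell(x)\subset D\subset B_n(x)$.

We work on $D$ with its complement wired and taken as the root. Write $G=G_D$ and $\Theta=\theta_n$. By \eqref{E:reg},
\begin{equation}\label{E:reg2}
\Theta\le\E\sqrt{\psi_x}\le C\Theta\quad(x\in\Gamma),\qquad\theta_s\le C\Theta\Big(\frac{\ell}{s+2}\Big)^\delta\quad(-1\le s\le\ell).
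\end{equation}

Let $h^T_i=\sum_{z\in T}W_{iz}$ and $\pi(x)=(Gh^T)(x)/\psi_x\in[0,1]$. For $x\in\Gamma$, the cube $B_{b-x_1}(x)$ lies in $D$. Its boundary is covered by the $d2^d$ images, under the symmetries of the cube, of the orthant $\{z_1=b+1,\ z_i\ge x_i\}$ of one face. This orthant lies in $T$. Since $G$ dominates the Green function of the cube, subadditivity of the square root gives $\E\sqrt{\psi_x\pi(x)}\ge\Theta/(d2^d)$. By Cauchy--Schwarz and \eqref{E:reg2},
\begin{equation}\label{E:steer}
\E\big[\sqrt{\psi_x}\,\pi(x)\big]\ge c_1\Theta .
\end{equation}

\subsection{Good points}
Let $k_0=\lfloor\log_2\ell\rfloor-j$, which is non-negative if $n_0$ is large. For $x\in\Gamma$ define
\[
U_{-1}=\emptyset,\qquad U_k=B_{2^k-1}(x)\quad(0\le k\le k_0),\qquad U_{k_0+1}=D .
\]
Write $\psi_{(k)}=\psi_{U_k}(x)$ and $\Lambda_k=2^{-k}\ell$. For $-1\le k\le k_0$ put
\[
\Delta_k=G_{U_{k+1}}(x,x)-G_{U_k}(x,x),\qquad Z_k=\frac{\psi_{(k+1)}}{\psi_{(k)}},\qquad S_k=\frac{\Delta_k}{\psi_{(k)}^2}.
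\]
Call $x$ \emph{good} if $\Delta_k/\psi_x^2\le\Lambda_k^{1/2}$ for $-1\le k<k_0$ and $\Delta_{k_0}/\psi_x^2\le\gamma$.

\begin{lemma}\label{L:good}
Let $j\geq j(d)$ and $\gamma>0$. If $\delta$ is small in terms of $d$, $j$ and $\gamma$, then $\E[\sqrt{\psi_x};\,x\text{ is not good}]\le c_1\Theta/2$.
\end{lemma}
\begin{proof}
We have $\E[Z_k\mid\beta_{U_k}]=1$. By \eqref{E:expm},
\begin{equation}\label{E:ZS}
\E\big[e^{-\lambda Z_k-\lambda^2S_k/2}\mid\beta_{U_k}\big]=e^{-\lambda}\qquad(\lambda\geq0).
\end{equation}
Hence $\E[1-e^{-\lambda^2S_k/2}\mid\beta_{U_k}]\le\lambda$. Taking $\lambda=u^{-1/2}$ gives $\P(S_k>u\mid\beta_{U_k})\le3u^{-1/2}$.

Let $k<k_0$. By Jensen's inequality and then conditional Cauchy--Schwarz,
\[
\E\big[\sqrt{\psi_x};S_k>\Lambda_k^{1/6}\big]\le\E\big[\sqrt{\psi_{(k)}Z_k};S_k>\Lambda_k^{1/6}\big]\le C\Lambda_k^{-1/24}\,\E\sqrt{\psi_{(k)}} .
\]
Also
\[
\E\big[\sqrt{\psi_x};\psi_{(k)}/\psi_x>\Lambda_k^{1/6}\big]\le\Lambda_k^{-1/12}\,\E\sqrt{\psi_{(k)}} .
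\]
Outside these two events, $\Delta_k/\psi_x^2\le\Lambda_k^{1/2}$. Since $\E\sqrt{\psi_{(k)}}\le C\Theta\Lambda_k^{\delta}$, the scales $k<k_0$ contribute at most $C\Theta\sum_{k<k_0}\Lambda_k^{-1/48}\le C2^{-j/48}\Theta$. This is at most $c_1\Theta/4$ for large $j$.

For $k=k_0$, let $Q$ be the probability measure with density proportional to $\sqrt{\psi_{(k_0)}}$, and write $Z=Z_{k_0}$, $S=S_{k_0}$. Then $Q[Z]=1$. By \eqref{E:reg}, $Q[\sqrt Z]\ge(C2^j)^{-\delta}$. So $Q[(\sqrt Z-1)^2]\to0$ as $\delta\to0$ with $j$ fixed, uniformly in all other data. By \eqref{E:ZS},
\[
Q\big[e^{-Z}(1-e^{-S/2})\big]=Q[e^{-Z}]-e^{-1}\to0 .
\]
Thus $\Delta_{k_0}/\psi_x^2=S/Z^2$ tends to $0$ in $Q$-probability. For small $\delta$ we have $\E\sqrt{\psi_{(k_0)}}\le2\Theta$, so
\[
\E\big[\sqrt{\psi_x};S/Z^2>\gamma\big]\le2\Theta\,Q(S/Z^2>\gamma)^{1/2}\le c_1\Theta/4 .\qedhere
\]
\end{proof}

\subsection{A charge with small energy}
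Choose $x_1,\dots,x_\ell\in\Gamma$ with $|x_i|_\infty=i$, so that $|x_i-x_{i'}|_\infty\ge|i-i'|$. Define a random measure on these points by
\[
\mu(x_i)=\frac{\sqrt{\psi_{x_i}}}{\ell\,\Theta}\,\mathbf 1\{x_i\text{ is good}\}.
\]
By \eqref{E:pair} and \eqref{E:reg2},
\[
\E[\mu(x_i)\mu(x_{i'})]\le C\ell^{-2}\Big(\frac{\ell}{1+|i-i'|}\Big)^{2\delta}.
\]
Hence, for $1\le r\le\ell$,
\begin{equation}\label{E:spread}
\sum_{|i-i'|\le r}\E[\mu(x_i)\mu(x_{i'})]\le C(r/\ell)^{1-2\delta}.
\end{equation}
In particular, the total mass of $\mu$ has second moment at most $C$. By \eqref{E:steer} and Lemma \ref{L:good}, $\E\langle\mu,\pi\rangle\ge c_1/2$. The Paley--Zygmund inequality gives
\begin{equation}\label{E:PZ}
\P(\langle\mu,\pi\rangle\ge c_1/4)\ge c_2 .
\end{equation}

The Green function of the network with conductances $c_{ij}$, killed outside $D$, is $g(x,y)=G(x,y)/(\psi_x\psi_y)$. Let $\mathcal E$ be the Dirichlet form of this network. Write
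\[
g(x,\cdot)=\sum_{k=-1}^{k_0}f_k^x,\qquad f_k^x(y)=\frac{G_{U_{k+1}}(x,y)-G_{U_k}(x,y)}{\psi_x\psi_y}.
\]
The function $f_k^x$ is supported in $U_{k+1}$, and $\mathcal E(f_k^x)=\Delta_k/\psi_x^2$.

For $k<k_0$, the functions $f_k^{x_i}$ and $f_k^{x_{i'}}$ are $\mathcal E$-orthogonal unless $|i-i'|\le2^{k+2}$. Since $\mu$ charges only good points, \eqref{E:spread} gives
\[
\E\,\mathcal E\Big(\sum_x\mu(x)f_k^x\Big)\le C\Lambda_k^{1/2}\Lambda_k^{-1+2\delta}\le C\Lambda_k^{-1/4}.
\]
For $k=k_0$, the same expectation is at most $C\gamma$. By Minkowski's inequality,
\[
\big(\E\,g(\mu,\mu)\big)^{1/2}\le C2^{-j/8}+C\sqrt\gamma .
\]
Given $\kappa>0$, we can therefore fix $j$ and $\gamma$, and then $\delta$ and $n_0$, so that
\begin{equation}\label{E:event}
\P\big(\langle\mu,\pi\rangle\ge c_1/4,\ g(\mu,\mu)\le\kappa\big)\ge c_2/2 .
\end{equation}

\subsection{Proof of Proposition \ref{P:slow}}
On the event in \eqref{E:event}, let $\mu'$ be the restriction of $\mu$ to $\{g(\mu,\cdot)\le8\kappa/c_1\}$. The mass removed is at most $c_1/8$, so $\langle\mu',\pi\rangle\ge c_1/8$. By the maximum principle, $g(\mu',\cdot)\le8\kappa/c_1$ everywhere.

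For $x\in\Gamma$ let $q(x)=(WG_{D\setminus\Gamma}h^T)(x)$. Decomposing paths at their last visit to $\Gamma$ gives $(Gh^T)(y)=\sum_{x\in\Gamma}G(y,x)q(x)$ for $y\in\Gamma$. Therefore
\[
\frac{c_1}8\le\langle\mu',\pi\rangle=\sum_{x\in\Gamma}g(\mu',x)\,\psi_xq(x)\le\frac{8\kappa}{c_1}\sum_{x\in\Gamma}\psi_xq(x).
\]
Given $W$ and $\beta_{D\setminus\Gamma}$, the last sum has expectation $\eta_0:=\sum_{x\in\Gamma}q(x)$. By Markov's inequality, it exceeds $4\eta_0/c_2$ with probability at most $c_2/4$. It follows that
\[
\P(\eta_0\ge c_3/\kappa)\ge c_2/4 .
\]

Now consider the graph $B_{K\ell}$ with free boundary, with $\Gamma$ and $T$ wired, and with the root at one of these two vertices. The field $\beta_{D\setminus\Gamma}$ has the same law as before. The effective weight between $\Gamma$ and $T$ is at least $\eta_0$, because it is a sum over a larger set of paths. So on this graph $Y(\Gamma,T;\kappa/c_3)\le1-c_2/8$. Iterating \eqref{E:sub},
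\[
\rr(\Gamma,T;B_{K\ell})\le(1+\kappa/c_3)^{\lceil8/c_2\rceil}-1 .
\]
This is at most $\eps$ for small $\kappa$. Since $T\subset\{z:\langle z,v\rangle\ge\ell\}$, hypothesis $\mathbf H(\ell,\eps)$ follows. \qed

\section{Proofs of the Main Theorems}\label{S:proofs}
We first record a continuity estimate. For $w,w'\in[w_c/2,w_c+1]$ and $n\geq1$,
\begin{equation}\label{E:lip}
|\theta_n(w)-\theta_n(w')|\le Cn^{d/2}|w-w'| .
\end{equation}
To see this, let $P$ and $P'$ be the densities of the two models on the wired cube. In case (G), take the joint densities of $(W,t)$. Since $\E\psi_0=1$, Cauchy--Schwarz bounds the left side by $2\|\sqrt P-\sqrt{P'}\|_2$. In case (C), the normalization of \eqref{E:meas} gives
\[
\int\sqrt{PP'}=\Big(\frac{2\sqrt{ww'}}{w+w'}\Big)^{|B_n|/2}.
\]
In case (G), this integral is a product of at most $Cn^d$ factors $\Gamma(\frac{w+w'}2)/\sqrt{\Gamma(w)\Gamma(w')}$, where $\Gamma$ denotes Euler's function. In both cases $1-\int\sqrt{PP'}\le Cn^d|w-w'|^2$, which proves \eqref{E:lip}.

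\subsection{The Upper Bound: Proof of Theorem \ref{T:main}}
Take $\eps_0$ from Proposition \ref{P:crit}, and the corresponding $\delta$ and $n_0$ from Proposition \ref{P:slow}. Put $\alpha=\delta/2$.

Let $w<w_c$, and suppose that $\theta_L>(L+2)^{-\alpha}$ for some $L\ge(n_0+2)^2$. Choose $n\in[-1,L]$ maximizing $\theta_n(n+2)^\delta$. Then \eqref{E:reg} holds. Moreover,
\[
(n+2)^\delta\ge\theta_L(L+2)^\delta>(L+2)^{\delta/2},
\]
so $n\ge n_0$. The two propositions give $\theta_\infty(w)>0$, which contradicts \eqref{E:phases}.

Hence $\theta_L(w)\le CL^{-\alpha}$ for all $L\ge1$ and all $w<w_c$. The constants do not depend on $w$, so \eqref{E:lip} extends the bound to $w=w_c$.

\subsection{The Lower Bound: Proof of Theorem \ref{T:main}}
Let $S=\partial B_n$, so that $|S|=2d(2n+1)^{d-1}$. Work in the wired cube $B_{L+n+1}$. Since $H\psi=0$,
\[
\psi_0=\psi_{B_n}(0)\sum_{y\in S}\mu(y)\psi_y
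\]
for a probability measure $\mu$ determined by $\beta_{B_n}$ and the weights of the edges meeting $B_n$. Condition on these data. Wiring $S$ can only increase the conditional expectation of $\sqrt{\langle\mu,\psi\rangle}$, by Poudevigne's theorem, and it removes the dependence on the conditioning. With \eqref{E:g}, this gives
\[
\theta_{L+n+1}\le\theta_n\int\big(1-Y(S,\partial;c)\big)\,m(dc).
\]
Running the walk from $\partial$ shows that $1-Y(S,\partial;c)\le\sum_{y\in S}(1-Y(y,\partial;c))$. Using \eqref{E:g} again,
\[
\theta_{L+n+1}\le\theta_n\sum_{y\in S}\E\sqrt{\psi_y}\le|S|\,\theta_n\theta_L .
\]
For $w>w_c$, let $L\to\infty$ and divide by $\theta_\infty>0$. We obtain $|S|\theta_n(w)\ge1$. Now let $w\downarrow w_c$. \qed

\subsection{Two-Point Functions: Proof of Theorem \ref{T:two}}
By \eqref{E:g} and Lemma \ref{L:mono}, $\E_0\sqrt{\psi_v}$ increases if we replace $\Lambda$ by a large box containing it. Let $s=\lfloor|v|_\infty/2\rfloor-1$, and move the root to a vertex $o$ outside $B_s(0)\cup B_s(v)$. By \eqref{E:pair},
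\[
\E_0\sqrt{\psi_v}=\E_o\sqrt{\psi_0\psi_v}\le\theta_s^2\le C|v|^{-2\alpha}.
\]
The function $p\mapsto\E_0\psi_v^p$ is log-convex and equals $1$ at $p=0$ and $p=1$. Interpolation gives the stated bound. \qed

\subsection{Order Parameter and Escape Probability: Proof of Theorem \ref{T:cons}}
By Theorem \ref{T:main} and \eqref{E:lip},
\[
\theta_\infty(w)\le\theta_n(w)\le Cn^{-\alpha}+Cn^{d/2}(w-w_c).
\]
Optimizing over $n$ gives the first claim.

If the VRJP leaves $B_n$ before returning to $0$, then the time it has spent at $0$ is its first holding time. This holding time exceeds $c$ with probability $e^{-2dwc}$ in case (C), and with probability $(1+c)^{-2dw}$ in case (G). By \eqref{E:Ytheta}, for $c\geq1$ the escape probability at $w_c$ is at most
\[
(1+c)^{-2dw_c}+C\sqrt c\;n^{-\alpha}.
\]
Take $c=n^\alpha$. In case (G) the jump chain is the ERRW, so this proves the claim for both walks. \qed

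\begin{thebibliography}{BLPS}
\bibitem[ACK]{ACK} O.~Angel, N.~Crawford and G.~Kozma. Localization for linearly edge reinforced random walks. \emph{Duke Math. J.} 163 (2014).
\bibitem[BH]{BH} R.~Bauerschmidt and T.~Helmuth. Spin systems with hyperbolic symmetry: a survey. arXiv:2109.02566.
\bibitem[BLPS]{BLPS} Q.~Berger, A.~Legrand, R.~Poudevigne and C.~Sabot. A random polymer approach to the weak disorder phase of the vertex reinforced jump process. arXiv:2503.10209.
\bibitem[BR]{BR} A.~Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502.
\bibitem[C]{C} N.~Crawford. Supersymmetric hyperbolic $\sigma$-models and decay of correlations in two dimensions. arXiv:1912.05817.
\bibitem[CZ]{CZ} A.~Collevecchio and X.~Zeng. A note on recurrence of the vertex reinforced jump process and fractional moments localization. arXiv:1804.02739.
\bibitem[DS]{DS} M.~Disertori and T.~Spencer. Anderson localization for a supersymmetric sigma model. \emph{Comm. Math. Phys.} 300 (2010).
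\bibitem[DST]{DST} M.~Disertori, C.~Sabot and P.~Tarr\`es. Transience of edge-reinforced random walk. \emph{Comm. Math. Phys.} 339 (2015).
\bibitem[DSZ]{DSZ} M.~Disertori, T.~Spencer and M.~R.~Zirnbauer. Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. \emph{Comm. Math. Phys.} 300 (2010).
\bibitem[GM]{GM} G.~Grimmett and J.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London A} 430 (1990).
\bibitem[KN]{KN} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. Preprint, 2024.
\bibitem[KP]{KP} G.~Kozma and R.~Peled. Power-law decay of weights and recurrence of the two-dimensional VRJP. \emph{Electron. J. Probab.} 26 (2021).
\bibitem[LW]{LW} G.~Letac and J.~Weso{\l}owski. Multivariate reciprocal inverse Gaussian distributions from the Sabot--Tarr\`es--Zeng integral. \emph{J. Multivariate Anal.} 175 (2020).
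\bibitem[P]{P} R.~Poudevigne-Auboiron. Monotonicity and phase transition for the VRJP and the ERRW. \emph{J. Eur. Math. Soc.} 26 (2024). Theorem numbers refer to arXiv:1911.02181.
\bibitem[PW]{PW} R.~Poudevigne and P.~Wildemann. $\HH^{2|2}$-model and vertex-reinforced jump process on regular trees: infinite-order transition and an intermediate phase. arXiv:2309.01221.
\bibitem[R]{R} V.~Rapenne. About the asymptotic behaviour of the martingale associated with the vertex reinforced jump process on trees and $\Z^d$. arXiv:2207.12683.
\bibitem[S]{S} C.~Sabot. Polynomial localization of the 2D-vertex reinforced jump process. \emph{Electron. Commun. Probab.} 26 (2021).
\bibitem[ST]{ST} C.~Sabot and P.~Tarr\`es. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem[STZ]{STZ} C.~Sabot, P.~Tarr\`es and X.~Zeng. The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs. \emph{Ann. Probab.} 45 (2017).
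\bibitem[SZ]{SZ} C.~Sabot and X.~Zeng. A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs. \emph{J. Amer. Math. Soc.} 32 (2019).
\bibitem[Z]{Z} M.~R.~Zirnbauer. Fourier analysis on a hyperbolic supermanifold with constant curvature. \emph{Comm. Math. Phys.} 141 (1991).
\end{thebibliography}
\end{document}
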